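# A finite Kazhdan–Lusztig formula for all finite-dimensional simple modules of super Yangians and quantum affine superalgebras of type A

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Arakawa [A] determined which simple modules of the degenerate affine Hecke algebra survive the Drinfeld functor to $Y(\mathfrak{gl}_m)$, and found their images. He deduced a finite Kazhdan–Lusztig formula for every finite-dimensional simple module. We extend these results to $Y(\mathfrak{gl}_{m|n})$ and to $U_q(\widehat{\mathfrak{gl}}_{m|n})$, for $q$ not a root of unity.

**Previous results.** In the even case, formulas of this type are known for quantum affine algebras of type A [V], for simply laced types [N], and for shifted Yangians [BK]. In the super case the best results we know are the following.

* Lu–Mukhin [LM] and Kwon–Lee [KL] studied the super Schur–Weyl functors, which send simple modules to simple modules or zero. These functors reach only polynomial modules. Unlike in the even case, most simple modules are not polynomial, even after a one-dimensional twist.
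* Tableau formulas give the $q$-characters of skew and polynomial evaluation modules [LM, HZ3].
* Cheng–Wang [CW], using [LP], proved a character formula for simple modules of integer weight over finite $W$-superalgebras of type A, which are quotients of shifted super Yangians. It uses dual canonical bases of mixed tensor products and holds in a completed Grothendieck group, so the sums are in general infinite. It also covers infinite-dimensional modules, which we do not treat.
* For quantum affine superalgebras, Lee [L] proposed a Frenkel–Mukhin type algorithm for integral highest weights and showed that it fails for some simple modules. Neguț–Tsymbaliuk [NT] give shuffle algebra models of simple modules. We know of no earlier general character formula in this case.

**What is new.** For both algebras, all $m,n\ge1$, and arbitrary complex parameters, we prove:

1. A pattern-avoidance criterion for a simple Hecke module to survive, and a formula for the highest weight of its image.
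2. Up to a one-dimensional twist, every finite-dimensional simple module becomes an explicit simple polynomial module after tensoring with explicit Kac modules.
3. A finite character formula for every finite-dimensional simple module. It uses only ordinary Kazhdan–Lusztig polynomials of symmetric groups, of rank bounded in terms of the degrees of the highest weight data.
4. A formula for all composition multiplicities in tensor products of such modules.

## 2. Statements

### 2.1 Algebras and modules

Let $\mathcal U=\mathcal U_{m|n}$ be one of the following.

* **(Y)** $Y(\mathfrak{gl}_{m|n})$, in the RTT presentation of [LM]. Put $\langle x\rangle=x$.
* **(Q)** $U_q(\widehat{\mathfrak{gl}}_{m|n})$, in the RTT presentation of [HZ2]. Fix $\log q$ and put $\langle x\rangle=q^x-q^{-x}$.

The group $\Gamma=\{x\in\mathbb C:\langle x\rangle=0\}$ meets $\mathbb Z$ only in $0$. Indices $i\le m$ are even, with $\sigma_i=1$. Indices $m<i\le m+n$ are odd, with $\sigma_i=-1$. All modules are finite-dimensional, and we ignore parity shifts.

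Let $V(\lambda)$ be the simple module of highest weight $\lambda=\sum\lambda_i\epsilon_i$ over $U(\mathfrak{gl}_{m|n})$ or $U_q(\mathfrak{gl}_{m|n})$. For $c\in\mathbb C$, the evaluation module $V(\lambda)_c$ is defined in case (Y) by
$$t_{ij}(u)\mapsto\delta_{ij}+\sigma_ie_{ij}/(u-c).$$
In case (Q), both generating matrices act by expansions of $(S-zq^{2c}T)/(1-zq^{2c})$, where $S,T$ are the triangular generating matrices of $U_q(\mathfrak{gl}_{m|n})$.

A *regular* module is a subquotient of a tensor product of evaluation modules. In case (Q), both generating matrices act on it by one rational matrix in $z=q^{-2u}$, whose entries we again call $t_{ij}(u)$. Let $\mathcal G_{m|n}$ be the Grothendieck ring spanned by the simple regular modules. It is commutative, because the $q$-character $\chi_q$ is an injective homomorphism to a commutative ring [LM, HZ3].

A vector is *singular* if it is killed by all $t_{ij}(u)$ with $i<j$. Let $L(\zeta)$ be the simple module with a singular vector on which $t_{ii}(u)$ acts by $\zeta_i(u)$. Put
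$$\phi_a=\frac{\langle u-a+1\rangle}{\langle u-a\rangle},\qquad \psi_b=\frac{\langle u-b-1\rangle}{\langle u-b\rangle},$$
$$K(\alpha,\beta)=V\big((\beta-\alpha)(\epsilon_1+\dots+\epsilon_m)\big)_\beta .$$
The highest weight of $K(\alpha,\beta)$ is $\langle u-\alpha\rangle/\langle u-\beta\rangle$ in the even positions and $1$ in the odd positions.

Call $x,y$ *close* if $\langle x-y+k\rangle=0$ for some integer $k$ with $|k|\le m+n$. If $\alpha,\beta$ are not close, $K(\alpha,\beta)$ is a typical Kac module, of dimension $2^{mn}$.

### 2.2 Multisegments

A *segment* is a set $[a,b]=\{a,a+1,\dots,b\}\subset\mathbb C/\Gamma$. A *multisegment* $\mathfrak m$ is a finite formal sum of segments. It has $\#\mathfrak m$ segments, of total length $|\mathfrak m|$. Inequalities between elements of $\mathbb C/\Gamma$ include the assertion that their difference is an integer.

Let $R$ be the polynomial ring over $\mathbb Z$ on symbols $e[a,b]$, one for each segment. Set $e[a,a-1]=1$, and $e[a,b]=0$ for $b<a-1$. This is the Grothendieck ring of the affine Hecke algebras of type A, degenerate in case (Y). The simple modules form a basis $Z(\mathfrak m)$, given as follows [AS, CG].

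Suppose $\mathfrak m$ lies in one coset of $\mathbb Z$, with beginnings $a_1\ge\dots\ge a_r$ and ends $b_1\ge\dots\ge b_r$. Let $w\in S_r$ be the longest permutation with $\mathfrak m=\sum_i[a_{w(i)},b_i]$. Then
$$Z(\mathfrak m)=\sum_{x\ge w}(-1)^{\ell(x)-\ell(w)}P_{xw_0,ww_0}(1)\prod_{i=1}^r e[a_{x(i)},b_i].\tag{1}$$
In general $Z(\mathfrak m)$ is the product of these expressions over the cosets of $\mathbb Z$.

Let $\mathfrak m^{\mathrm t}$ be the Zelevinsky dual of $\mathfrak m$, computed by the Mœglin–Waldspurger algorithm [MW]. Let $\mathfrak m_{(k)}$ be obtained by deleting the last $k$ elements of every segment, so that segments of length at most $k$ disappear.

For a segment $[a,b]$ of length $k$, let $E[a,b]$ be the $k$-th exterior power of the vector representation, evaluated at $a$. Let $H[a,b]=V(k\epsilon_1)_b$ be the $k$-th symmetric power, evaluated at $b$. Define a ring homomorphism
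$$\pi=\pi_{m|n}:R\to\mathcal G_{m|n},\qquad e[a,b]\mapsto\big[E[a,b]\big].$$
In case (Y), this is the map induced by the Drinfeld functor [A, LM].

### 2.3 The image of a simple Hecke module

Call $\mathfrak m$ *admissible* if it contains no $n+1$ segments $[a_0,b_0],\dots,[a_n,b_n]$ with
$$a_0<\dots<a_n,\qquad b_0<\dots<b_n,\qquad b_0-a_n\ge m-n.\tag{2}$$
Define $\zeta^{\mathfrak m}$, for $1\le i\le m$ and $1\le j\le n$, by
$$\zeta^{\mathfrak m}_i=\prod_{\substack{[a,b]\in\mathfrak m\\ \text{length}\ge i}}\phi_a,\qquad 
\zeta^{\mathfrak m}_{m+j}=\prod_{\substack{[a,b]\in(\mathfrak m_{(m)})^{\mathrm t}\\ \text{length}\ge j}}\psi_b .\tag{3}$$

**Theorem 1.** If $\mathfrak m$ is not admissible, then $\pi Z(\mathfrak m)=0$. If $\mathfrak m$ is admissible, then $\pi Z(\mathfrak m)=[L(\zeta^{\mathfrak m})]$. Distinct admissible multisegments give non-isomorphic modules.

For $n=0$, condition (2) says that a segment is longer than $m$, and the statement is Arakawa's.

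### 2.4 Arbitrary simple modules

The classification theorems [RZ2, HZ1, HZ2] can be stated as follows. Up to tensoring with a one-dimensional module, every simple module is $L(\mathfrak p,\mathfrak r,f):=L(\zeta)$, where
$$\zeta_i=f\prod_{\substack{[a,b]\in\mathfrak p\\ \text{length}\ge i}}\phi_a\quad(i\le m),\qquad 
\zeta_{m+j}=\prod_{\substack{[a,b]\in\mathfrak r\\ \text{length}\ge j}}\psi_b,\qquad 
f=\prod_{s=1}^d\frac{\langle u-\xi_s\rangle}{\langle u-\eta_s\rangle}.\tag{4}$$
The segments of $\mathfrak p$ have length less than $m$, and those of $\mathfrak r$ have length less than $n$. They encode the Drinfeld polynomials at the even nodes. The numbers $\xi_s,\eta_s\in\mathbb C$ are arbitrary.

Let $\Pi$ consist of all $\xi_s,\eta_s$, the beginnings of the segments of $\mathfrak p$, and the ends of the segments of $\mathfrak r$. Choose a factorization
$$f\prod_{[a,b]\in\mathfrak r^{\mathrm t}}\phi_a^{-1}=\prod_{s=1}^k\frac{\langle u-\gamma_s\rangle}{\langle u-\delta_s\rangle},\qquad k\le d+|\mathfrak r|.\tag{5}$$
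One exists, since the left side is already written in this form. For an integer $N\ge1$ put $\alpha_s=\delta_s-N$ and $\beta_s=\gamma_s+N$, and define
$$K=K(\alpha_1,\beta_1)\otimes\dots\otimes K(\alpha_k,\beta_k),$$
$$\mathfrak m=\mathfrak p+\sum_{[a,b]\in\mathfrak r^{\mathrm t}}[a,b+m]+\sum_{s=1}^k\sum_{j=1}^N\Big([\gamma_s+j,\gamma_s+j+m-1]+[\delta_s+1-j,\delta_s+m-j]\Big).\tag{6}$$

Call $N$ *good* if no $\alpha_s$ or $\beta_s$ is close to an element of $\Pi$, and no $\alpha_s$ is close to any $\beta_{s'}$. Since $\Gamma\cap\mathbb Z=0$, all but finitely many $N$ are good.

**Theorem 2.** Let $L=L(\mathfrak p,\mathfrak r,f)$ and let $N$ be good. Then $\mathfrak m$ is admissible and $L\otimes K\cong L(\zeta^{\mathfrak m})$.

**Theorem 3 (character formula).** With the same notation,
$$\chi_q(L)=\frac{Z(\mathfrak m^{\mathrm t})\big|_{e[a,b]\,\mapsto\,\chi_q(H[a,b])}}{\prod_{s=1}^k\chi_q\big(K(\alpha_s,\beta_s)\big)}.\tag{7}$$
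The numerator is given by the finite formula (1), and the denominator is not a zero divisor. The sum of the integers $r$ over the groups $S_r$ that occur is
$$\#\mathfrak m^{\mathrm t}\le|\mathfrak p|+(3m+1)|\mathfrak r|+2md.$$

The ingredients of (7) are explicit; see §6.

**Theorem 4 (multiplicities).** Let $L_1,\dots,L_p$ be simple modules of the form (4). Take $N$ good for the union of their sets $\Pi$ and all their parameters $\alpha_s,\beta_s$ together. Let $\mathfrak m_i$ and $K_i$ be attached to $L_i$ as above, and let $\kappa$ be the product of the highest weights of all the Kac factors. Write
$$Z(\mathfrak m_1)\cdots Z(\mathfrak m_p)=\sum_{\mathfrak n} c_{\mathfrak n}Z(\mathfrak n).$$
Then the decomposition into distinct simple classes is
$$[L_1\otimes\dots\otimes L_p]=\sum_{\mathfrak n\text{ admissible}}c_{\mathfrak n}\,[L(\zeta^{\mathfrak n}\kappa^{-1})].$$

## 3. Quoted facts

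We realize each regular module as a subquotient of some $\bigotimes_sV(\lambda^s)_{c_s}$, and put
$$\hat t_{ij}(u)=t_{ij}(u)\prod_s\langle u-c_s\rangle.$$
This is an entire function of $u$. Facts (F1)–(F3) are immediate from the presentations.

**(F1)** The operator $t_{ij}$ has weight $\epsilon_i-\epsilon_j$. On a tensor product it acts by
$$\sum_k\pm(t_{ik}\otimes1)(1\otimes t_{kj})=\sum_k\pm(1\otimes t_{kj})(t_{ik}\otimes1).$$
Both signs are $+$ when $k$ has the parity of $i$ or of $j$. The same formulas hold for $\hat t$. At $u=\infty$ in case (Y), or $z=0$ in case (Q), the matrix $(t_{ij})$ is triangular with invertible diagonal.

**(F2)** On $V(\lambda)_c$, the operator $\hat t_{ii}(u)$ acts on the weight space $\nu$ by $\langle u-c+\sigma_i\nu_i\rangle$. For $i\ne j$, $\hat t_{ij}(u)$ is a constant operator times a nowhere vanishing function of $u$.

**(F3)** For an interval $J$ of indices, the $t_{ij}$ with $i,j\in J$ satisfy the relations of the corresponding smaller algebra $\mathcal U_J$. The substitution $(q,u,c)\mapsto(q^{-1},-u,-c)$ identifies $\mathcal U_{0|n}$ and its evaluation modules with $\mathcal U_{n|0}$ and its evaluation modules.

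**(F4)** Call a linear form $\varphi$ *cosingular* if $\varphi\circ t_{ij}(u)=0$ for all $i>j$. By the triangular decomposition [G, HZ1, HZ2], a simple module has exactly one line of singular vectors and one line of cosingular forms, and they pair nontrivially. Its highest weight determines it. By the transposition automorphism, the same holds with the order of the indices reversed.

Conversely, a regular module with these properties is simple. Indeed, by considering maximal weights, every nonzero submodule contains the singular line, and every proper submodule is killed by the cosingular line.

**(F5)** $V(\lambda)$ is a quotient of a Kac module [K, RZ1]. So each of its weights is a weight of the simple $\mathfrak{gl}_m\oplus\mathfrak{gl}_n$-module of highest weight $\lambda$, minus a sum of distinct roots $\epsilon_i-\epsilon_j$ with $i\le m<j$.

The weights of the $k$-th exterior power are the $\nu\in\mathbb Z_{\ge0}^{m+n}$ with sum $k$ and $\nu_i\le1$ for $i\le m$, each with multiplicity one. For $l\le m$, every constituent of the $l$-th tensor power of the vector representation has highest weight supported on the even indices [S, BKK].

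**(F6)** On the $\mathcal U_{p|0}$-module $V(\mu)_c$, the matrix $(\hat t_{ij}(u))$ and its transpose are invertible operators on $\mathbb C^p\otimes V(\mu)$, unless $\langle u-c+\mu_i+k\rangle=0$ for some $i$ and some integer $k$ with $|k|<p$. This follows from the two quantum comatrix identities [M, §1.9; JLM]. They invert these matrices up to the quantum determinant at $u$ or $u+p-1$. The quantum determinant at $u$ is $\prod_i\langle u-c+\mu_i-i+1\rangle$, up to a nonvanishing factor.

**(F7)** For $p>|\mathfrak m|$, $\pi_{p|0}Z(\mathfrak m)$ is the class of the simple module whose highest weight is given by the first formula in (3). See [A] for (Y), and [CP] and [DDF, Ch. 4] for (Q).

We also use the following facts about $R$.

**(Z1)** The element $\prod_{[a,b]\in\mathfrak m}e[a,b]-Z(\mathfrak m)$ is a nonnegative combination of basis elements. The maps $Z(\mathfrak m)\mapsto Z(-\mathfrak m)$ and $Z(\mathfrak m)\mapsto Z(\mathfrak m^{\mathrm t})$ are ring involutions. The dual $[a,b]^{\mathrm t}$ is the sum of the singletons in $[a,b]$ [Ze, MW].

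**(Z2)** Let $\partial_y:R\to R[y]$ be the ring homomorphism $e[a,b]\mapsto e[a,b]+y\,e[a,b-1]$. The leading term in $y$ of $\partial_yZ(\mathfrak m)$ is $y^{\#\mathfrak m}Z(\mathfrak m_{(1)})$ [Ze, Theorem 8.1].

**(Z3)** Let $W$ have basis $w_{\Delta,c}$ for $c\in\Delta\in\mathfrak m$, graded by $c$. Set $w_{\Delta,c}=0$ for $c\notin\Delta$, and let $Xw_{\Delta,c}=w_{\Delta,c+1}$. Let $C(\mathfrak m)$ be the space of operators of degree $-1$ commuting with $X$. The graded Jordan blocks of a generic $Y\in C(\mathfrak m)$ are supported on the segments of $\mathfrak m^{\mathrm t}$ [MW].

## 4. Proof of Theorem 1

**Lemma 5.** The multisegment $\mathfrak m$ is admissible if and only if all segments of $(\mathfrak m_{(m)})^{\mathrm t}$ have length at most $n$.

*Proof.* Put $\mathfrak n=\mathfrak m_{(m)}$. An operator commuting with $X$ is determined by its values on the vectors $w_{[a,b],a}$. Hence $C(\mathfrak n)$ has a basis of operators
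$$Y_{\Delta',\Delta}:w_{\Delta,c}\mapsto w_{\Delta',c-1},$$
one for each pair $\Delta=[a,b]$, $\Delta'=[a',b']$ in $\mathfrak n$ with $a'<a\le b'+1\le b$.

By (Z3), $\mathfrak n^{\mathrm t}$ has a segment longer than $n$ if and only if $Y^n\ne0$ for some $Y\in C(\mathfrak n)$. The basis operators have nonnegative entries. So this happens if and only if some product $Y_{\Delta_0,\Delta_1}\cdots Y_{\Delta_{n-1},\Delta_n}$ is nonzero.

Write $\Delta_i=[a_i,b'_i]$. Such a product exists and is nonzero exactly when the $a_i$ and the $b_i'$ strictly increase and $a_n-n\le b_0'$. Indeed, these conditions imply $a_{i+1}\le b_i'+1$, and the product sends the generator $w_{\Delta_n,a_n}$ to $w_{\Delta_0,a_n-n}$.

With $b_i=b_i'+m$, this is (2). Finally, any segments satisfying (2) have $b_i-a_i\ge b_0-a_n+n\ge m$, so they do contribute to $\mathfrak n$. ∎

Call a subquotient of a tensor product of modules $E[a,b]$ *polynomial*. Its weights have nonnegative integer coordinates. For such a module $M$ and an interval $J$, let $M^J$ be the sum of the weight spaces whose weights are supported on $J$. This is the truncation functor of super duality; compare [KL].

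**Lemma 6.** The functor $M\mapsto M^J$ to $\mathcal U_J$-modules is exact, respects tensor products, and sends $E[a,b]$ to $E[a,b]$. For $j\notin J$, $t_{jj}(u)$ acts as $1$ on $M^J$.

If $M$ is simple and $J$ is an initial or final interval, then $M^J$ is simple or zero. For initial $J$, it is nonzero exactly when it contains the highest weight vector of $M$.

*Proof.* If $j\notin J$ and $i\ne j$, then $t_{ij}$ kills $M^J$, because weights have no negative coordinates. The first paragraph now follows from (F1), (F2), and the characters in (F5).

Let $M$ be simple and $J$ initial. If $i<j$ are not both in $J$, then $j\notin J$. So a $\mathcal U_J$-singular vector of $M^J$ is singular in $M$.

If $i>j$ and $i\notin J$, the image of $t_{ij}$ has positive $i$-th weight coordinate. So a cosingular form on $M^J$, extended by zero on the other weight spaces, is cosingular on $M$.

A nonzero $M^J$ has a nonzero singular vector and a nonzero cosingular form, so (F4) gives both claims. For final $J$, reverse the order of the indices. ∎

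We now prove Theorem 1 in five steps.

**Step 1: $\pi_{m|n}Z(\mathfrak m)$ is zero or a simple class.** Take $m'>\max(m,|\mathfrak m|)$. Consider the simple polynomial $\mathcal U_{m'|n}$-modules whose weights have coordinate sum $|\mathfrak m|$.

By (F5) and Lemma 6, their truncations to the first $m'$ indices are nonzero and simple. These truncations are pairwise non-isomorphic, because the omitted components of the highest weights all equal $1$.

The truncation of $\pi_{m'|n}Z(\mathfrak m)$ is $\pi_{m'|0}Z(\mathfrak m)$, a simple class by (F7). Hence $\pi_{m'|n}Z(\mathfrak m)$ is a simple class. Truncating it to the last $m+n$ indices proves the claim.

**Step 2: the odd components, for $n>|\mathfrak m|$.** For polynomial $M$ and $\nu\in\mathbb Z_{\ge0}^m$, let $M_\nu$ be the sum of the weight spaces whose first $m$ coordinates equal $\nu$. It is a $\mathcal U_{0|n}$-module. Put
$$\rho(M)=\sum_\nu y^\nu[M_\nu]\in\mathcal G_{0|n}[y_1,\dots,y_m].$$

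The map $\rho$ is multiplicative. To see this, filter $M\otimes M'$ by $\nu_1+\dots+\nu_m$ on the first factor. For $i,j>m$, the terms of (F1) with $k\le m$ strictly lower this degree. The other terms preserve it and form the coproduct of $\mathcal U_{0|n}$.

By (F5), the identity
$$\rho\,\pi_{m|n}=\pi_{0|n}\,\partial_{y_m}\cdots\partial_{y_1}\tag{8}$$
holds on each $e[a,b]$, and therefore on $R$. Order monomials lexicographically, with $y_1$ first. By (Z2), the leading term of $\partial_{y_m}\cdots\partial_{y_1}Z(\mathfrak m)$ is $y^{\nu^0}Z(\mathfrak m_{(m)})$, where $\nu^0_i$ counts the segments of $\mathfrak m$ of length at least $i$.

Under (F3), the $\mathcal U_{0|n}$-module $E[a,b]$, for a segment of length $l<n$, becomes $V(l\epsilon_1)_{-a}$. Its highest weight is $(\prod_{c\in[-b,-a]}\phi_c,1,\dots,1)$. By (F7), its class is $\pi_{n|0}Z(-[a,b]^{\mathrm t})$. So (Z1) gives, under this identification,
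$$\pi_{0|n}Z(\mathfrak m_{(m)})=\pi_{n|0}Z\big(-(\mathfrak m_{(m)})^{\mathrm t}\big).$$
By (F7) and the identity $\phi_{-b}(-u)=\psi_b(u)$, this is the class of the simple $\mathcal U_{0|n}$-module of highest weight $(\zeta^{\mathfrak m}_{m+j})_j$. In particular, it is nonzero.

By (8) and Step 1, $\pi Z(\mathfrak m)=[M]$ for a simple module $M$. Its highest weight vector $v$ has the lexicographically largest weight, so $v\in M_{\nu^0}$. It is singular there, so $t_{m+j,m+j}(u)v=\zeta^{\mathfrak m}_{m+j}v$.

**Step 3: the even components.** By (Z1) and Step 1, $M$ is a subquotient of $E=\bigotimes_{[a,b]\in\mathfrak m}E[a,b]$.

The space $E_{\nu^0}$ is spanned by tensors in which every factor has lexicographically maximal first $m$ weight coordinates. For a segment of length $l$, these coordinates are $\min(l,m)$ ones followed by zeros. Each such factor is killed by $t_{pp'}$ whenever $p<p'$ and $p\le m$.

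For $i\le m$, expand $t_{ii}$ by (F1) into terms $\pm t_{ik_1}\otimes t_{k_1k_2}\otimes\dots\otimes t_{k_{r-1}i}$. If the closed sequence of indices is not constant, it has a step from its minimum $p\le m$ to some $p'>p$. That term kills $E_{\nu^0}$. By (F2), the remaining term acts by $\zeta_i^{\mathfrak m}$. Thus $M=L(\zeta^{\mathfrak m})$ when $n>|\mathfrak m|$.

**Step 4: arbitrary $n$.** Apply Steps 2 and 3 with some $n'>\max(n,|\mathfrak m|)$, and truncate to the first $m+n$ indices. The $(m+j)$-th coordinate of the weight of $v$ counts the segments of $(\mathfrak m_{(m)})^{\mathrm t}$ of length at least $j$. By Lemmas 5 and 6, the truncation is nonzero exactly when $\mathfrak m$ is admissible. It then has highest weight (3).

**Step 5: distinctness.** The functions $\phi_a$, for $a\in\mathbb C/\Gamma$, are multiplicatively independent, as their divisors show. So are the $\psi_b$.

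For admissible $\mathfrak m$, the odd components of $\zeta^{\mathfrak m}$ therefore determine $(\mathfrak m_{(m)})^{\mathrm t}$. This determines all segments of $\mathfrak m$ longer than $m$. The even components then determine the remaining segments. ∎

## 5. Tensoring with a Kac module

For a regular module $M$, consider the operators
$$A(u)=(\hat t_{ij}(u))_{i,j\le m}\ \text{ on }\mathbb C^m\otimes M,\qquad D(u)=(\hat t_{ji}(u))_{i,j>m}\ \text{ on }\mathbb C^n\otimes M.$$
Note the transposition in $D$. Let $\Sigma_A(M)$ and $\Sigma_D(M)$ be the sets of $u\in\mathbb C$ at which they are not invertible.

**Lemma 7.**

(a) These sets can only shrink on passing to a subquotient. For $M_1\otimes M_2$, each is contained in the union of the corresponding sets for $M_1$ and $M_2$.

(b) Every point of $\Sigma_A(K(\alpha,\beta))$ is close to $\alpha$. Every point of $\Sigma_D(K(\alpha,\beta))$ is close to $\beta$.

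(c) The module $L(\mathfrak p,\mathfrak r,f)$ has a regular realization for which every point of $\Sigma_A\cup\Sigma_D$ is close to an element of $\Pi$.

*Proof.* (a) The statement on subquotients is linear algebra. Grade $M_1\otimes M_2$ by $\nu_1+\dots+\nu_m$ on the first factor. By (F1), $A$ and $D$ are block triangular for this grading. Their diagonal parts are $A_{M_1}A_{M_2}$ and $D_{M_2}D_{M_1}$.

(b) Take composition series of $V(\lambda)_c$ over the even and odd blocks. By (F3) and (F6):

* a point of $\Sigma_A$ satisfies $\langle u-c+\mu_i+k\rangle=0$ with $i\le m$ and $|k|<m$;
* a point of $\Sigma_D$ satisfies $\langle u-c-\mu_j+k\rangle=0$ with $j>m$ and $|k|<n$.

Here $k$ is an integer and $\mu$ is a weight of $V(\lambda)$. For $K(\alpha,\beta)$ we have $c=\beta$. By (F5), $\mu_i\in\beta-\alpha-\{0,\dots,n\}$ and $\mu_j\in\{0,\dots,m\}$. This proves (b).

(c) A tensor product of highest weight vectors is singular, and the highest weights multiply. So $L(\mathfrak p,\mathfrak r,f)$ is a subquotient of the tensor product of:

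* the modules $K(\xi_s,\eta_s)$;
* the modules $E[a,b]$ for $[a,b]\in\mathfrak p$;
* the modules $V(\epsilon_{m+1}+\dots+\epsilon_{m+l})_b$ for $[a,b]\in\mathfrak r$ of length $l$.

The last two kinds have integer weights with $-n\le\mu_i\le1$ for $i\le m$, and $0\le\mu_j\le m+1$ for $j>m$. By the proof of (b), their exceptional points are close to their evaluation points. Now apply (a) and (b). ∎

The next proposition is the key step. For $\mathfrak{gl}_{1|1}$, compare the criterion by zeros and poles in [HZ2]. The leading-component argument that opens its proof is a standard device for Yangian tensor products; see [M].

**Proposition 8.** Let $L$ be simple and regular. If $\beta\notin\Sigma_A(L)$ and $\alpha\notin\Sigma_D(L)$, then $L\otimes K(\alpha,\beta)$ is simple.

*Proof.* Write $K=K(\alpha,\beta)$, with weight spaces $K_\mu$. Let $v^+$ be its highest weight vector, taken even, and let $\varphi^+$ be the corresponding coordinate form.

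The $\mathfrak{gl}_m\oplus\mathfrak{gl}_n$-module with the highest weight of $K$ is one-dimensional. So by (F5), for $k\ne j$,
$$\varphi^+\circ t_{kj}=0\ \text{ unless }k\le m<j,\qquad t_{kj}v^+=0\ \text{ unless }j\le m<k.\tag{9}$$

*Singular vectors.* Let $v\in L\otimes K$ be nonzero and singular. By (F1),
$$\sum_k\pm(\hat t_{ik}(u)\otimes1)(1\otimes\hat t_{kj}(u))v=0\qquad(i<j).\tag{10}$$

We first show that $v_0=(1\otimes\varphi^+)v$ is nonzero. Choose $\mu$ maximal such that the component $v_\mu$ of $v$ in $L\otimes K_\mu$ is nonzero. Fix $p<j$, and project the equations (10), for all $i<j$, to $L\otimes K_{\mu+\epsilon_p-\epsilon_j}$.

The terms with $k\ge j$ vanish, because they involve $v_{\mu+\epsilon_p-\epsilon_k}=0$. By the last sentence of (F1), the matrix $(\pm\hat t_{ik}(u))_{i,k<j}$ on $L$ is invertible for generic $u$. Hence the projection of $(1\otimes\hat t_{kj}(u))v$ is zero for every $k<j$.

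Taking $k=p$ gives $(1\otimes \hat t_{pj}(u))v_\mu=0$. This holds for all $p<j$, so $v_\mu\in L\otimes v^+$. Thus $v_0\ne0$.

Now put $w_{kj}(u)=(1\otimes\varphi^+)(1\otimes\hat t_{kj}(u))v$. By (F2), $w_{jj}(u)$ equals $\langle u-\alpha\rangle v_0$ for $j\le m$, and $\langle u-\beta\rangle v_0$ for $j>m$. For $i\le m<j$, apply $1\otimes\varphi^+$ to (10), set $u=\beta$, and use (9). This gives
$$\sum_{k\le m}\hat t_{ik}(\beta)\,w_{kj}(\beta)=0 .$$
Since $A(\beta)$ is invertible on $L$, we get $w_{kj}(\beta)=0$ for $k\le m<j$. By (F2) and (9), $w_{kj}(u)=0$ for all $u$ and all $k\ne j$.

Applying $1\otimes\varphi^+$ to (10) now gives $\hat t_{ij}(u)v_0=0$ for all $i<j$. So $v\mapsto v_0$ embeds the singular vectors of $L\otimes K$ in those of $L$. They therefore form a line.

*Cosingular forms.* Let $\varphi\ne0$ be cosingular. Then
$$\sum_k\pm\varphi\circ(1\otimes\hat t_{kj}(u))(\hat t_{ik}(u)\otimes1)=0\qquad(i>j).\tag{11}$$
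Choose $\mu$ maximal with $\varphi(L\otimes K_\mu)\ne0$. Fix $p>j$, and restrict the equations (11), for all $i>j$, to $L\otimes K_{\mu+\epsilon_j-\epsilon_p}$.

The terms with $k\le j$ vanish by maximality. The transpose of $(\pm\hat t_{ik}(u))_{i,k>j}$ is generically invertible. So $\varphi\circ(1\otimes\hat t_{pj}(u))$ vanishes on this space. Since this holds for all $p>j$, (F4) shows that $\mu$ is the highest weight of $K$. Thus $\varphi_0=\varphi(\,\cdot\otimes v^+)$ is nonzero.

Let $\omega_{kj}(u)\in L^*$ be the restriction of $\varphi\circ(1\otimes\hat t_{kj}(u))$ to $L\otimes v^+$. For $j\le m$ we have $\omega_{jj}(\alpha)=0$. So for $j\le m<i$, equations (9) and (11) give
$$\sum_{k>m}\omega_{kj}(\alpha)\circ\hat t_{ik}(\alpha)=0.$$
This says that the row vector $(\omega_{kj}(\alpha))_{k>m}$ is annihilated by $D(\alpha)$, so it is zero. By (F2) and (9), $\omega_{kj}(u)=0$ for all $k\ne j$. Then (11) shows that $\varphi_0$ is cosingular on $L$. So the cosingular forms on $L\otimes K$ also form a line.

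The two lines are spanned by the top weight vector and its coordinate form. By (F4), $L\otimes K$ is simple. ∎

**Corollary 9.** Let $L$ be simple and regular, with every point of $\Sigma_A(L)\cup\Sigma_D(L)$ close to an element of a set $\Pi$. Suppose that no $\alpha_s$ or $\beta_s$ is close to an element of $\Pi$, and that no $\alpha_s$ is close to any $\beta_{s'}$. Then $L\otimes K(\alpha_1,\beta_1)\otimes\dots\otimes K(\alpha_k,\beta_k)$ is simple.

*Proof.* Add the factors one at a time. By Lemma 7, each point of $\Sigma_A$ of a partial product is close to an element of $\Pi$ or to some $\alpha_s$. Each point of $\Sigma_D$ is close to an element of $\Pi$ or to some $\beta_s$. So Proposition 8 applies at every step. ∎

## 6. Proofs of Theorems 2–4

**Proof of Theorem 2.** By Lemma 7(c) and Corollary 9, $L\otimes K$ is simple. Its highest weight is (4) with $f$ replaced by $fg$, where
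$$g=\prod_s\frac{\langle u-\alpha_s\rangle}{\langle u-\beta_s\rangle}.$$

In (6), only the segments $[a,b+m]$ are longer than $m$. Hence $(\mathfrak m_{(m)})^{\mathrm t}=\mathfrak r$. By Lemma 5, $\mathfrak m$ is admissible, and the odd components of (3) and (4) agree.

For the even components, telescoping gives
$$\prod_{j=1}^N\phi_{\gamma_s+j}\,\phi_{\delta_s+1-j}=\frac{\langle u-\gamma_s\rangle}{\langle u-\beta_s\rangle}\cdot\frac{\langle u-\alpha_s\rangle}{\langle u-\delta_s\rangle}.$$
By (5), the segments of $\mathfrak m$ outside $\mathfrak p$ therefore contribute exactly $fg$ to each $\zeta_i^{\mathfrak m}$ with $i\le m$. So the two simple modules have the same highest weight. ∎

**Proof of Theorem 3.** Theorem 1 gives $\pi Z([a,b]^{\mathrm t})=\big[H[a,b]\big]$, since the highest weight is $(\langle u-a+1\rangle/\langle u-b\rangle,1,\dots,1)$. By (Z1), the substitution $e[a,b]\mapsto\big[H[a,b]\big]$ therefore sends $Z(\mathfrak m^{\mathrm t})$ to $\pi Z(\mathfrak m)$. By Theorems 1 and 2, this equals $[L][K]$.

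Apply $\chi_q$. The top weight term of $\chi_q(K)$ is a single invertible monomial, so $\chi_q(K)$ is not a zero divisor. This proves (7).

By (Z3), $\#\mathfrak m^{\mathrm t}\le\dim\ker Y$ for every $Y\in C(\mathfrak m)$. The last sum in (6) consists of $2k$ families, each made of $N$ consecutive translates of a segment of length $m$. On each family, let $Y$ be the sum of the isomorphisms $Y_{\Delta-1,\Delta}$. Its kernel there has dimension $m$. Let $Y$ be zero on the other segments. Then
$$\#\mathfrak m^{\mathrm t}\le|\mathfrak p|+(m+1)|\mathfrak r|+2km\le|\mathfrak p|+(3m+1)|\mathfrak r|+2md.\qquad∎$$

**Proof of Theorem 4.** Put $K=K_1\otimes\dots\otimes K_p$. By commutativity and Theorems 1 and 2,
$$[L_1\otimes\dots\otimes L_p]\,[K]=\sum_{\mathfrak n\text{ admissible}}c_{\mathfrak n}[L(\zeta^{\mathfrak n})],$$
and the simple classes on the right are distinct.

By Lemma 7(a) and (c), Corollary 9 applies to every composition factor $L(\zeta)$ of $L_1\otimes\dots\otimes L_p$. It gives $L(\zeta)\otimes K\cong L(\zeta\kappa)$. The map $\zeta\mapsto\zeta\kappa$ is injective, so comparing coefficients proves the theorem. ∎

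**The ingredients of (7).** The $q$-character of $H[a,b]$ is the one-row tableau sum of [LM, HZ3].

If $\beta-\alpha$ is an integer at least $n$, then $\chi_q(K(\alpha,\beta))$ is the tableau sum for the rectangle with $m$ rows and $\beta-\alpha$ columns. All but $n$ columns of such a tableau are forced, and their contribution telescopes. This leaves $2^{mn}$ terms, which depend algebraically on $\alpha,\beta$, or on $q^\alpha,q^\beta$ in case (Q). The action on the Kac module depends algebraically on the same parameters. By Zariski density, the same expression holds whenever $\alpha,\beta$ are not close.

For ordinary characters, put $x_i=e^{\epsilon_i}$ and $y_j=e^{\epsilon_{m+j}}$. Then $H[a,b]$ contributes the complete supersymmetric function $h_{b-a+1}(x|y)$, and $K(\alpha,\beta)$ contributes
$$(x_1\cdots x_m)^{\beta-\alpha}\prod_{i,j}(1+y_j/x_i).$$

**Example.** Take $(m|n)=(1|2)$, $\mathfrak p=0$, $\mathfrak r=[0,0]$ and $f=\langle u-1\rangle/\langle u\rangle$. Then $L$ is a twist of the dual vector representation, and is not polynomial. In (5) take $k=1$, $\gamma_1=1$ and $\delta_1=-1$. Then $K=K(-N-1,N+1)$ and $\mathfrak m^{\mathrm t}=[-N,0]+[1,N+1]$. Theorem 3 reads
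$$[L][K]=\big[H[-N,0]\big]\big[H[1,N+1]\big]-\big[H[-N,N+1]\big].$$
Put $B=(1+y_1/x_1)(1+y_2/x_1)$. Then $h_l=x_1^lB$ for $l\ge2$, and we obtain
$$\operatorname{ch}L=B-1=\frac{y_1y_2}{x_1}\big(x_1^{-1}+y_1^{-1}+y_2^{-1}\big),$$
which is the expected character.
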